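\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amstext,mathrsfs}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\usepackage{times}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\Acal{\mathcal{A}}
\newcommand\Cscr{\mathscr{C}}
\newcommand\ba{\mathbf{a}}
\newcommand\be{\mathbf{e}}
\newcommand\bn{\mathbf{n}}
\newcommand\bp{\mathbf{p}}
\newcommand\bq{\mathbf{q}}
\newcommand\bt{\mathbf{t}}
\newcommand\bv{\mathbf{v}}
\newcommand\bx{\mathbf{x}}
\newcommand\by{\mathbf{y}}
\newcommand\bN{\mathbf{N}}
\newcommand\bnu{{\boldsymbol{\nu}}}
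\newcommand\zero{\mathbf{0}}
\newcommand\B{\mathbb{B}}
\newcommand\C{\mathbb{C}}
\newcommand\D{\mathbb{D}}
\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathrm{e}}
\renewcommand\imath{\mathfrak{i}}
\newcommand\Flux{\mathrm{Flux}}
\newcommand\Area{\mathrm{Area}}
\newcommand\Per{\mathrm{Per}}
\newcommand\Hess{\mathrm{Hess}}
\newcommand\II{\mathrm{II}}

\begin{document}
\title[Flux and rigidity of embedded minimal surfaces]{Flux and rigidity of complete embedded minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Choi, Meeks, and White proved in 1990 that a properly embedded minimal surface in $\R^3$ with more than one end has only one isometric minimal immersion into $\R^3$ up to congruence. The isometry conjecture asserts the same for every complete embedded minimal surface other than the helicoid. We prove this conjecture, with no assumption on topology, curvature, or properness. In particular, every intrinsic isometry of a complete embedded minimal surface extends to an isometry of $\R^3$. Our main result is that the plane and the helicoid are the only complete embedded minimal surfaces with zero flux. We show that the complement of a properly embedded minimal surface of positive genus contains an extremal conformal minimal disc, and that the flux along the boundary of this disc cannot vanish.
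\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $M$ be a connected minimal surface in $\R^3$. A piecewise smooth closed curve $\gamma$ in $M$ is {\em two-sided} if $M$ has a continuous unit normal field $\bN$ along $\gamma$. The {\em flux} of $M$ along such a curve is the vector
\begin{equation}\label{eq:flux}
	\Flux(\gamma)=\int_\gamma \bN\times d\bx \in\R^3,
\end{equation}
which is defined up to sign. We say that $M$ has {\em zero flux} if all these vectors vanish. An oriented minimal surface has zero flux if and only if it is the real part of a holomorphic null curve in $\C^3$. The surface $M$ is {\em rigid} if every isometric minimal immersion $M\to\R^3$ is the restriction of an isometry of $\R^3$. A surface with nonzero flux is rigid, while the helicoid, which can be bent onto the catenoid, is not. Throughout the paper, {\em embedded} means injectively immersed; properness is assumed only where we say so.

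The {\em isometry conjecture} of Meeks and of Choi, Meeks, and White says that the helicoid is the only complete embedded minimal surface in $\R^3$ which is not rigid. We refer to \cite[Section 1]{MT}, \cite[Remark 5.6]{MPR}, and the list of problems in \cite{MP} for its history. Choi, Meeks, and White \cite{CMW} proved it for properly embedded surfaces with more than one end. It was established for several classes of periodic surfaces by Meeks and Rosenberg \cite{MR89} and P\'erez \cite{Perez}, among others, and for surfaces of finite genus by Meeks and Tinaglia \cite{MT}. Meeks, P\'erez, and Ros \cite[Section 5.2]{MPR} reduced the general case to that of properly embedded surfaces with infinite genus and one end, which has remained open. In this paper we prove that
\begin{itemize}
\item a connected complete embedded minimal surface in $\R^3$ with zero flux is a plane or a helicoid (Theorem \ref{th:zeroflux}), and hence
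\item the isometry conjecture holds, and every intrinsic isometry of a connected complete embedded minimal surface extends to $\R^3$ (Theorem \ref{th:rigid}).
\end{itemize}
Embeddedness is essential. Indeed, by Alarc\'on and Forstneri\v c \cite{AF}, every conformal minimal immersion of an open Riemann surface can be deformed to one with zero flux.

The usual way to find a curve with nonzero flux is to look for a closed plane section of the surface, and this requires information about its behaviour at infinity. Our argument instead has some resemblance to the work of Drinovec Drnov\v sek and Forstneri\v c \cite{DF}, which builds on \cite{FK}. They study a domain $\Omega\subset\R^n$ through an extremal problem for the conformal minimal discs in $\Omega$. They estimate these discs by using the minimal convexity of $\Omega$, test functions with subharmonic logarithm, and lifts to the tube $\Omega\times\imath\R^n$. We consider an extremal problem in the two minimally convex domains into which a properly embedded minimal surface $M$ divides $\R^3$. The quantity to be made extremal is here the area of the disc, rather than its derivative at the centre, so the estimates in \cite{DF} do not apply and we prove the ones we need.

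In Section \ref{sec:definition} we recall the second variation of area for a minimal surface $\Sigma$ whose boundary is free to move on $M$. Since $M$ is minimal, the second variation is a quadratic form $Q_\Sigma$ which depends only on the metric of $\Sigma$. We call $\Sigma$ {\em freely stable} if $Q_\Sigma\ge 0$.

In Section \ref{sec:extremal} we minimize area among the surfaces which cut a given handle of a minimally convex domain, and obtain a freely stable surface of finite area (Theorem \ref{th:extremal}). For compact domains, free boundary problems of this kind go back to Courant \cite{Courant} and Meeks and Yau \cite{MY}. Our domain is unbounded and its boundary need not have bounded curvature, so the minimizer could a priori reach infinity through a narrowing gap. In Section \ref{sec:disc} we rule this out by showing that a proper freely stable surface of finite area is a compact disc (Theorem \ref{th:disc}).

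Section \ref{sec:normal} contains the main new step. We prove that the integral of the unit normal of a freely stable disc over its boundary is never zero (Theorem \ref{th:normal}). For a disc meeting $M$ orthogonally, this integral is the flux of $M$. If it vanishes, then the boundary of the disc lifts to a closed curve in the tube over $M$. We span this curve by a harmonic disc and build from its derivative two test functions whose second variations have a negative sum. A different relation between flux and free boundary surfaces of least area was found by Eichmair and Koerber \cite{EK}, who estimated from below the flux of the ends of an embedded minimal surface of finite total curvature.

In Section \ref{sec:zeroflux} we combine these results. For properly embedded surfaces of positive genus, which is the case that was open, nothing more is needed. For the remaining surfaces we use the classification in genus zero and the reduction of Meeks, P\'erez, and Ros. The isometry conjecture is deduced in Section \ref{sec:rigid}, and Section \ref{sec:problems} lists some questions.

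\section{Freely stable minimal surfaces}\label{sec:definition}

We write $\D=\{z\in\C:|z|<1\}$ and $\T=b\D$, and $\B(\bp,r)\subset\R^3$ is the open ball with centre $\bp$ and radius $r$. The dot denotes the Euclidean inner product on $\R^3$ and its complex bilinear extension to $\C^3$.

Let $\Sigma$ be a smooth oriented immersed minimal surface in $\R^3$ with boundary $b\Sigma$. We denote by $\bn$ its unit normal and by $K\le 0$ its Gaussian curvature. Along $b\Sigma$, let $\bnu$ be the outward unit conormal and $\bt$ the unit tangent with $\bnu\times\bt=\bn$. The geodesic curvature $\kappa$ of $b\Sigma$ is given by $\nabla_\bt\bnu=\kappa\bt$, so $\kappa=1$ for the flat unit disc.

\begin{definition}\label{def:stable}
The surface $\Sigma$ is {\em freely stable} if
\begin{equation}\label{eq:Q}
	Q_\Sigma(\phi):=\int_\Sigma\bigl(|\nabla\phi|^2+2K\phi^2\bigr)\,dA+\int_{b\Sigma}\kappa\phi^2\,ds\ \ge\ 0
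\end{equation}
for every smooth function $\phi:\Sigma\to\R$ with compact support.
\end{definition}

The function $\phi$ need not vanish on $b\Sigma$. By approximation, \eqref{eq:Q} then holds for all Lipschitz functions with compact support.

Let $\Omega\subset\R^3$ be a domain with smooth boundary and outward unit normal $\bN$, and let $\II(\bv,\bv)=D_\bv\bN\cdot\bv$ be the second fundamental form of $b\Omega$. The domain is {\em minimally convex} if the trace of $\II$ is nonnegative. A {\em free boundary minimal surface in $\Omega$} is a smooth minimal surface $\Sigma\subset\overline\Omega$, properly embedded in $\R^3$, such that $b\Sigma=\Sigma\cap b\Omega$ and $\bnu=\bN$ on $b\Sigma$.

\begin{proposition}\label{prop:stable}
Let $\Sigma$ be an oriented free boundary minimal surface of finite area in a minimally convex domain $\Omega$.
\begin{enumerate}[\rm (a)]
\item Assume that $\Sigma$ has a neighbourhood $V\subset\R^3$ such that no flow of a smooth vector field, tangent to $b\Omega$ and with compact support in $V$, decreases the area of $\Sigma$. Then $\Sigma$ is freely stable.
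\item If $b\Omega$ is a minimal surface, then its flux along a compact component $\gamma$ of $b\Sigma$ equals $\int_\gamma \bn\,ds$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\phi$ be a smooth function with compact support on $\Sigma$. Since $\bn$ is tangent to $b\Omega$ along $b\Sigma$, the field $\phi\bn$ extends to a vector field as in (a). The second derivative of area under its flow is
\[
	\int_\Sigma\bigl(|\nabla\phi|^2+2K\phi^2\bigr)\,dA-\int_{b\Sigma}\II(\bn,\bn)\phi^2\,ds
\]
(see e.g.\ \cite{Ambrozio}), and it is nonnegative by assumption. From $\bnu=\bN$ we get $\II(\bt,\bt)=\kappa$, so minimal convexity gives $-\II(\bn,\bn)\le\kappa$. This proves (a). Part (b) follows from $\bN\times\bt=\bnu\times\bt=\bn$.
\end{proof}

\section{A domain with a handle contains an extremal surface}\label{sec:extremal}

We say that a domain $\Omega\subset\R^3$ {\em has a handle} if there are smooth simple closed curves $\alpha\subset\Omega$ and $\beta\subset\R^3\setminus\Omega$ with nonzero linking number.

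\begin{theorem}\label{th:extremal}
Let $\Omega\subset\R^3$ be a (not necessarily bounded) minimally convex domain with smooth boundary. If $\Omega$ has a handle, then there is a connected, oriented, freely stable free boundary minimal surface $\Sigma$ in $\Omega$ with finite area and nonempty boundary.
\end{theorem}

We use standard facts on currents from \cite{Simon} and the following regularity theorem, in which $\Per(E;U)$ is the perimeter of a set $E$ in an open set $U$. Its interior part is classical. For the boundary part, see Taylor \cite{Taylor}, Gr\"uter and Jost \cite{GJ}, and Gr\"uter \cite{Gruter}.

\begin{enumerate}[\rm (R)]
\item Let $B\subset\R^3$ be an open ball and $U=B\cap\Omega$. Assume that $E\subset U$ has finite perimeter in $U$, and that $\Per(E;U)\le\Per(E';U)$ for every $E'\subset U$ which agrees with $E$ outside a compact subset of $B$. Then the closure in $B$ of the reduced boundary of $E$ in $U$ is a smooth embedded minimal surface. Its boundary is its intersection with $b\Omega$, and it meets $b\Omega$ orthogonally.
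\end{enumerate}

\begin{proof}[Proof of Theorem \ref{th:extremal}]
Let $\ell\ne0$ be the linking number of $\alpha$ and $\beta$. Choose a closed $2$-form $\omega$ with compact support in $\Omega$ which is Poincar\'e dual to $\alpha$. Consider the integer multiplicity rectifiable $2$-currents $T$ in the open set $\Omega$ which have finite mass and satisfy
\begin{equation}\label{eq:class}
	\partial T=0\ \ \text{in $\Omega$},\qquad T(\omega)=\ell.
\end{equation}
Since $\beta\cap\Omega=\varnothing$, the restriction to $\Omega$ of a suitably oriented Seifert surface of $\beta$ is such a current. Conditions \eqref{eq:class} are preserved under weak convergence because $\omega$ has compact support. By the Federer--Fleming compactness theorem, there is a current $T$ of least mass in this class. It is nonzero since $\ell\ne0$.

Let $X$ be the closure in $\R^3$ of the support of $T$. Fix $\bp\in X$ and a ball $B$ centred at $\bp$ which is so small that $U=B\cap\Omega$ is a simply connected Lipschitz domain. In $U$, the cycle $T$ is the boundary of the $3$-current given by an integer valued function $\vartheta$ of locally bounded variation. By the coarea formula, the mass measure of $T$ in $U$ is the sum of the perimeter measures of the nested sets $E_j=\{\vartheta\ge j\}$, $j\in\Z$ (see \cite[\S 27]{Simon}).

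Suppose that $E'\subset U$ has finite perimeter in $U$ and agrees with $E_j$ outside a compact subset of $B$. The current $T'=T+\partial([E']-[E_j])$ in $\Omega$ satisfies \eqref{eq:class}, since $d\omega=0$. Its mass exceeds that of $T$ by at most $\Per(E';U)-\Per(E_j;U)$, so this difference is nonnegative. Hence (R) applies to every $E_j$ and gives smooth surfaces $S_j$.

Their total area is finite. By the monotonicity formula (see \cite{GJ} for the boundary case), only finitely many of them meet a given smaller concentric ball. If $S_i$ and $S_j$ both contain $\bp$, then one lies on one side of the other, and their orientations agree at $\bp$, since $E_i$ and $E_j$ are nested. They therefore coincide near $\bp$, by the strong maximum principle if $\bp\in\Omega$ and by the Hopf boundary lemma if $\bp\in b\Omega$. Thus $X$ is an oriented free boundary minimal surface in $\Omega$, and $T$ has constant positive multiplicity on each of its components.

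Let $\Sigma$ be a component of $X$. It has finite area, so $b\Sigma\ne\varnothing$ by the monotonicity formula. The set $V=\R^3\setminus(X\setminus\Sigma)$ is an open neighbourhood of $\Sigma$. Let $\varphi_t$ be the flow of a vector field tangent to $b\Omega$ with compact support in $V$. Then $\varphi_t$ preserves $\Omega$, and $\varphi_t^*\omega-\omega$ is the differential of a form with compact support in $\Omega$. Hence the push-forward of $T$ by $\varphi_t$ satisfies \eqref{eq:class}. As $\varphi_t$ fixes $X\setminus\Sigma$, it follows that $\Area(\varphi_t(\Sigma))\ge\Area(\Sigma)$. By Proposition \ref{prop:stable} (a), $\Sigma$ is freely stable.
\end{proof}

\section{Freely stable surfaces of finite area are discs}\label{sec:disc}

In this section we show that the surface in Theorem \ref{th:extremal} is compact.

\begin{theorem}\label{th:disc}
Let $\Sigma\subset\R^3$ be a connected, oriented, properly embedded minimal surface with nonempty boundary. If $\Sigma$ is freely stable and has finite area, then it is a compact disc.
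\end{theorem}

For stable surfaces without boundary in manifolds of nonnegative scalar curvature, results of this type are due to Gromov and Lawson \cite[\S 8]{GL}. Carlotto and Franz \cite{CF} proved compactness of stable free boundary surfaces under strict curvature assumptions. As in Schoen and Yau \cite{SY}, we shall test stability with the length of the gradient of a harmonic function.

\begin{lemma}\label{lem:Bochner}
Let $\Sigma$ be freely stable. Assume that $u$ is a smooth nonconstant harmonic function on a connected open subset $W\subset\Sigma$, with $\partial_\bnu u=0$ on $W\cap b\Sigma$. Given $\epsilon>0$, set $h_\epsilon=\E^{-\epsilon u}|\nabla u|$. Then
\begin{equation}\label{eq:Cacc}
	\int_\Sigma\eta^2|\nabla h_\epsilon|^2\,dA\le\int_\Sigma h_\epsilon^2|\nabla\eta|^2\,dA
\end{equation}
for every Lipschitz function $\eta$ with compact support in $W$.
\end{lemma}

\begin{proof}
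In an isothermal coordinate with metric $\lambda^2|dz|^2$ we have $|\nabla u|=2|u_z|/\lambda$. The function $u_z$ is holomorphic and extends across the boundary by reflection. Hence $h_\epsilon$ is locally Lipschitz, its zeros are isolated, and $\Delta\log h_\epsilon=K$ away from the zeros. On the boundary we have $\nabla u=(\partial_\bt u)\bt$ and
$\Hess_u(\bt,\bnu)=\partial_\bt(\partial_\bnu u)-\kappa\,\partial_\bt u=-\kappa\,\partial_\bt u$.
The smooth function $h_\epsilon^2$ therefore satisfies
\[
	\tfrac12\Delta h_\epsilon^2=Kh_\epsilon^2+2|\nabla h_\epsilon|^2\ \ \text{a.e.\ on $W$},\qquad
	\tfrac12\partial_\bnu h_\epsilon^2=-\kappa h_\epsilon^2\ \ \text{on $W\cap b\Sigma$}.
\]
We expand $|\nabla(\eta h_\epsilon)|^2=h_\epsilon^2|\nabla\eta|^2+\frac12\nabla\eta^2\cdot\nabla h_\epsilon^2+\eta^2|\nabla h_\epsilon|^2$ and integrate the middle term by parts. This gives
\[
	0\le Q_\Sigma(\eta h_\epsilon)=\int_\Sigma\bigl(h_\epsilon^2|\nabla\eta|^2-\eta^2|\nabla h_\epsilon|^2+K\eta^2h_\epsilon^2\bigr)\,dA.
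\]
Since $K\le0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:disc}]
Suppose that $\Sigma$ is not compact. Let $\chi_R$ be the function on $\Sigma$ which equals $1$ for $|\bx|\le R$, $2-|\bx|/R$ for $R\le|\bx|\le2R$, and $0$ elsewhere. It has compact support, and its Dirichlet integral is at most $\Area(\Sigma)/R^2$. Extending these functions evenly to the Schottky double $\widehat\Sigma$, we see that $\widehat\Sigma$ is a parabolic open Riemann surface.

Fix $o\in\Sigma\setminus b\Sigma$. By Nakai's theorem \cite{Nakai}, a parabolic open Riemann surface carries an Evans--Selberg potential with pole at any given point. This is a harmonic function on $\widehat\Sigma\setminus\{o\}$ which equals $\log|z|+O(1)$ in a coordinate centred at $o$ and tends to $+\infty$ at the ideal boundary. Adding to it its reflection and restricting to $\Sigma$, we obtain a proper harmonic function $u:\Sigma\setminus\{o\}\to\R$ with the same behaviour at $o$ and at infinity, and with $\partial_\bnu u=0$ on $b\Sigma$. Set $h=|\nabla u|$. By the divergence theorem, the integral of $h$ over every regular level curve of $u$ is $2\pi$. The coarea formula gives
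\begin{equation}\label{eq:coarea}
	\int_\Sigma F(u)h^2\,dA=2\pi\int_\R F(t)\,dt
\end{equation}
for every Borel function $F\ge0$.

We apply \eqref{eq:Cacc} with $\eta=\chi_R\cdot\min\{\max\{u,0\},1\}$, where $R$ is so large that $\chi_R=1$ on $\{u\le1\}$. By \eqref{eq:coarea} we have $\int_{\{u>0\}}h_\epsilon^2\,dA=\pi/\epsilon$, and hence
\[
	\int_{\{u>1\}}\chi_R^2|\nabla h_\epsilon|^2\,dA\le C_1+\frac{\pi}{\epsilon R^2},\qquad
	C_1=\int_{\{0<u<1\}}h^4\,dA<\infty.
\]
Letting first $R\to\infty$ and then $\epsilon\to0$, Fatou's lemma yields
\begin{equation}\label{eq:energy}
	\int_{\{u>1\}}|\nabla h|^2\,dA\le C_1.
\end{equation}

Given $\tau>2$, set $A_\tau=\{\tau<u<2\tau\}$. Let $F$ be the continuous function which vanishes outside $[1,2\tau]$, equals $1$ on $[2,\tau]$, and is affine on $[1,2]$ and on $[\tau,2\tau]$. The function $F(u)h$ is Lipschitz with compact support in $\Sigma\setminus\{o\}$, so $\int_\Sigma\nabla(F(u)h)\cdot\nabla u\,dA=0$. Together with \eqref{eq:coarea}, \eqref{eq:energy}, and the Cauchy--Schwarz inequality, this gives
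\[
	\frac1\tau\int_{A_\tau}h^3\,dA=\int_{\{1<u<2\}}h^3\,dA+\int_\Sigma F(u)\nabla h\cdot\nabla u\,dA\le C_2\sqrt\tau
\]
with a constant $C_2>0$ independent of $\tau$. By \eqref{eq:coarea} and H\"older's inequality,
\[
	2\pi\tau=\int_{A_\tau}h^2\,dA\le\Bigl(\int_{A_\tau}h^3\,dA\Bigr)^{2/3}\Area(A_\tau)^{1/3}
	\le C_2^{2/3}\,\tau\,\Area(A_\tau)^{1/3}.
\]
Thus the areas of the pairwise disjoint sets $A_{2^k}$ $(k\ge2)$ are bounded away from zero. This contradicts the finiteness of the area of $\Sigma$.

Hence $\Sigma$ is compact, and the Gauss--Bonnet formula gives
\[
	0\le Q_\Sigma(1)=\int_\Sigma K\,dA+2\pi\chi(\Sigma).
\]
If $\Sigma$ is not a disc, then $\chi(\Sigma)\le0$, so $K\equiv0$ and $Q_\Sigma(1)=0$. The constant $1$ then lies in the kernel of the nonnegative form $Q_\Sigma$, which means that $\int_{b\Sigma}\kappa\phi\,ds=0$ for all $\phi$. So $\Sigma$ is a compact plane domain with $\kappa\equiv0$, which is impossible.
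\end{proof}

\section{The boundary integral of the normal of a freely stable disc}\label{sec:normal}

The following result is the heart of the paper. It does not involve any supporting surface.

\begin{theorem}\label{th:normal}
If $\Sigma$ is a freely stable compact immersed minimal disc in $\R^3$, then
\[
	\int_{b\Sigma}\bn\,ds\ne\zero.
\]
\end{theorem}

\begin{example}\label{ex:Enneper}
Let $\Sigma_r$ be the part $|z|\le r$ of Enneper's surface
\[
	z\mapsto\Re\bigl(z-z^3/3,\ \imath(z+z^3/3),\ z^2\bigr),
\]
whose metric is $(1+|z|^2)^2|dz|^2$. Up to sign, the third component of $\bn$ is $w=(1-|z|^2)/(1+|z|^2)$. The mean value of $\bn$ over $b\Sigma_r$ has length $|1-r^2|/(1+r^2)$. It vanishes for $r=1$, so the stability assumption cannot be omitted. For $r<1$, the function $w$ is a positive Jacobi function on $\Sigma_r$, and
\[
	Q_{\Sigma_r}(w\phi)=\int_{\Sigma_r}w^2|\nabla\phi|^2\,dA+\frac{1-3r^2}{1-r^2}\int_{|z|=r}w^2\phi^2\,d\theta.
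\]
Among these discs, the largest freely stable one has $r^2=1/3$, and on its boundary the mean value of $\bn$ has length $1/2$.
\qed\end{example}

We begin with preparations. Parameterize $\Sigma$ by a smooth orientation preserving conformal harmonic immersion $f:\overline\D\to\R^3$. Write $z=x+\imath y=r\E^{\imath\theta}$ and
\[
	\lambda=|f_x|=\E^\psi,\qquad H=f_{zz}\cdot\bn,\qquad \sigma=\Delta\psi=-K\lambda^2.
\]
In the rest of this section, $\nabla$ and $\Delta$ refer to the Euclidean metric on $\D$, and integrals over $\D$ are taken with respect to $dx\,dy$. We have $f_z\cdot f_z=0$ and $f_z\cdot f_{\bar z}=\lambda^2/2$, and the equations of Gauss and Weingarten read
\begin{equation}\label{eq:GW}
	f_{\bar z\bar z}=2\psi_{\bar z}f_{\bar z}+\overline H\bn,\qquad
	\bn_{\bar z}=-\frac{2\overline H}{\lambda^2}f_z,\qquad
	\sigma=\frac{4|H|^2}{\lambda^2}.
\end{equation}
Since $\kappa\,ds=(1+\psi_r)\,d\theta$, the form $Q=Q_\Sigma$ becomes
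\begin{equation}\label{eq:Qflat}
	Q(\phi)=\int_\D\bigl(|\nabla\phi|^2-2\sigma\phi^2\bigr)+\int_\T(1+\psi_r)\phi^2\,d\theta.
\end{equation}
For a smooth function $a:\overline\D\to\C$ and an integer $m$ we set
\[
	\partial_ma=a_z-m\psi_za,\qquad
	\bar\partial_ma=a_{\bar z}+m\psi_{\bar z}a=\lambda^{-m}(\lambda^ma)_{\bar z},
\]
and
\begin{equation}\label{eq:A}
	\Acal(a)=\int_\T\Im(\bar a\,da)=2\int_\D\bigl(|a_z|^2-|a_{\bar z}|^2\bigr).
\end{equation}
Thus $\Acal(a)$ is twice the signed area enclosed by the plane curve $a|_\T$, and $\Acal(\bar a)=-\Acal(a)$. We shall need the following versions of Kato's inequality and of the Bochner formula.

\begin{lemma}\label{lem:identity}
For every smooth function $a:\overline\D\to\C$ and $m\in\Z$ we have
\begin{equation}\label{eq:Kato}
	\bigl|\nabla|a|\bigr|\le|\partial_ma|+|\bar\partial_ma|\quad\text{a.e.\ on $\D$,}
\end{equation}
and
\begin{equation}\label{eq:identity}
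	m\int_\T(1+\psi_r)|a|^2\,d\theta=\Acal(z^ma)+\int_\D\bigl(m\sigma|a|^2-2|\partial_ma|^2+2|\bar\partial_ma|^2\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Where $a\ne0$, inequality \eqref{eq:Kato} follows from
\[
	(|a|^2)_z=\bar a\,\partial_ma+a\,\overline{\bar\partial_ma}\qquad\text{and}\qquad
	\bigl|(|a|^2)_z\bigr|=|a|\,\bigl|\nabla|a|\bigr|.
\]
On the zero set of $a$, the gradient of $|a|$ vanishes almost everywhere. Expanding the squares gives
\[
	|\partial_ma|^2-|\bar\partial_ma|^2=|a_z|^2-|a_{\bar z}|^2-\frac m2\nabla\psi\cdot\nabla|a|^2.
\]
By \eqref{eq:A} and Green's formula, it follows that
\[
	2\int_\D\bigl(|\partial_ma|^2-|\bar\partial_ma|^2\bigr)=\Acal(a)+m\int_\D\sigma|a|^2-m\int_\T\psi_r|a|^2\,d\theta.
\]
Since $\Acal(z^ma)=\Acal(a)+m\int_\T|a|^2\,d\theta$, this is \eqref{eq:identity}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:normal}]
Assume that $\int_{b\Sigma}\bn\,ds=\int_\T\lambda\bn\,d\theta=\zero$. Then $\bn$ is not constant. Hence the holomorphic function $H$ is not identically zero, and $\sigma>0$ on $\D$ outside a discrete set.

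By the assumption, $\lambda\bn\,d\theta$ has a primitive on $\T$. Its harmonic extension is a smooth map $\Phi:\overline\D\to\R^3$ satisfying
\begin{equation}\label{eq:Phi}
	\Phi_{z\bar z}=\zero\ \ \text{on $\D$},\qquad \Phi_\theta=\lambda\bn\ \ \text{on $\T$}.
\end{equation}
(The map $f+\imath\Phi$ is the harmonic disc mentioned in the introduction.) We decompose the holomorphic map $\Phi_z$ in the moving frame of $f$ by setting
\[
	v=\frac{2}{\lambda}\,\Phi_z\cdot\bn,\qquad
	q=\frac{4}{\lambda^2}\,\Phi_z\cdot f_z,\qquad
	p=\frac{4}{\lambda^2}\,\Phi_z\cdot f_{\bar z}.
\]
From \eqref{eq:GW} and \eqref{eq:Phi} we obtain
\[
	\bar\partial_2q=0,\qquad \bar\partial_1v=-\frac{\overline H}{\lambda}\,q,\qquad p_{\bar z}=\frac{2\overline H}{\lambda}\,v,
\]
and therefore
\begin{equation}\label{eq:interior}
	4|\bar\partial_1v|^2=\sigma|q|^2,\qquad |p_{\bar z}|^2=\sigma|v|^2.
\end{equation}
On $\T$ we have $2z\Phi_z=\Phi_r-\imath\lambda\bn$ and $2zf_z=\lambda(\bnu-\imath\bt)$. Since $\bn$ is orthogonal to $\bnu$ and $\bt$, it follows that
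\[
	zv=\frac{\Phi_r\cdot\bn}{\lambda}-\imath,\qquad
	z^2q=\frac{\Phi_r\cdot(\bnu-\imath\bt)}{\lambda},\qquad
	p=\frac{\Phi_r\cdot(\bnu+\imath\bt)}{\lambda}\qquad\text{on $\T$}.
\]
Thus $zv$ maps $\T$ into a straight line, and $z^2q=\bar p$ on $\T$. Consequently,
\begin{equation}\label{eq:boundary}
	\Acal(zv)=0,\qquad \Acal(z^2q)=-\Acal(p).
\end{equation}

We now evaluate $Q$ on the Lipschitz functions $|v|$ and $|q|$. Lemma \ref{lem:identity} with $m=1$ gives $|\nabla|v||^2\le2|\partial_1v|^2+2|\bar\partial_1v|^2$ and, in view of \eqref{eq:boundary},
\[
	\int_\T(1+\psi_r)|v|^2\,d\theta=\int_\D\bigl(\sigma|v|^2-2|\partial_1v|^2+2|\bar\partial_1v|^2\bigr).
\]
Inserting this in \eqref{eq:Qflat} and using \eqref{eq:interior}, we get
\begin{equation}\label{eq:Qv}
	Q(|v|)\le\int_\D\bigl(4|\bar\partial_1v|^2-\sigma|v|^2\bigr)=\int_\D\sigma\bigl(|q|^2-|v|^2\bigr).
\end{equation}
Since $\bar\partial_2q=0$, the same lemma with $m=2$ gives $|\nabla|q||\le|\partial_2q|$ and
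\[
	\int_\T(1+\psi_r)|q|^2\,d\theta=-\frac12\Acal(p)+\int_\D\bigl(\sigma|q|^2-|\partial_2q|^2\bigr).
\]
By \eqref{eq:Qflat}, \eqref{eq:A}, and \eqref{eq:interior}, it follows that
\begin{equation}\label{eq:Qq}
	Q(|q|)\le\int_\D\bigl(|p_{\bar z}|^2-|p_z|^2-\sigma|q|^2\bigr)\le\int_\D\sigma\bigl(|v|^2-|q|^2\bigr).
\end{equation}
The right hand sides of \eqref{eq:Qv} and \eqref{eq:Qq} add up to zero. As $Q$ is nonnegative, we conclude that $Q(|v|)=Q(|q|)=0$.

If $q\equiv0$, then \eqref{eq:Qv} gives $\int_\D\sigma|v|^2=0$, so $v\equiv0$. This is false, since $|v|\ge1$ on $\T$. Hence the open set $G=\{z\in\D:q(z)\ne0\}$ is nonempty. The function $|q|$ lies in the kernel of the nonnegative form $Q$, so
\[
	\Delta|q|=-2\sigma|q|\quad\text{on $G$}.
\]
On the other hand, $\lambda^2q$ is holomorphic, so $\Delta\log|q|=-2\sigma$ on $G$. This means that
\[
	\Delta|q|=-2\sigma|q|+\frac{|\nabla|q||^2}{|q|}\quad\text{on $G$}.
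\]
Comparing the two equations, we see that $|q|$ is locally constant on $G$. Hence $\sigma=0$ on $G$, which is a contradiction.
\end{proof}

\section{The plane and the helicoid are the only surfaces with zero flux}\label{sec:zeroflux}

We can now prove our main result.

\begin{theorem}\label{th:zeroflux}
A connected complete embedded minimal surface $M\subset\R^3$ with zero flux is a plane or a helicoid.
\end{theorem}

\begin{proof}[Proof when $M$ is proper]
In this case $M$ is orientable, and it is the common boundary of the two components $\Omega^\pm$ of $\R^3\setminus M$. Both are minimally convex.

Suppose that $M$ has positive (possibly infinite) genus. Choose smooth simple closed curves $\alpha,\beta\subset M$ which cross transversely at exactly one point. Pushing $\alpha$ slightly to either side of $M$ gives curves $\alpha^\pm\subset\Omega^\pm$. They bound an annulus which $\beta$ crosses exactly once, so their linking numbers with $\beta$ differ by $1$. Hence one of the domains $\Omega^\pm$ has a handle. By Theorems \ref{th:extremal} and \ref{th:disc}, there is a freely stable free boundary minimal disc $\Sigma$ in this domain. Proposition \ref{prop:stable} (b) and Theorem \ref{th:normal} show that the flux of $M$ along the simple closed curve $b\Sigma$ is
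\[
	\Flux(b\Sigma)=\int_{b\Sigma}\bn\,ds\ne\zero.
\]

Therefore $M$ has genus zero. By the classification of properly embedded minimal planar domains, completed by Meeks, P\'erez, and Ros \cite{MPR15}, $M$ is a plane, a helicoid, a catenoid, or one of Riemann's examples. (The simply connected case is due to Meeks and Rosenberg \cite{MR05}.) A surface of the last two kinds meets some plane transversely in a circle. The flux along this circle has a nonzero component normal to the plane, so these surfaces are excluded.
\end{proof}

The reduction of the general case to the proper one is due to Meeks, P\'erez, and Ros \cite[Corollary 5.5]{MPR}; see also \cite{MT} for finite genus. For completeness we give the argument, which rests on the following published results.

\begin{enumerate}[\rm (I)]
\item (Meeks and Rosenberg \cite{MR06}.) A connected complete embedded minimal surface in $\R^3$ with positive injectivity radius is proper.

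\item (Meeks, P\'erez, and Ros \cite[Theorem 1.1]{MPR}; we merge their items 5 and 6.) Let $M\subset\R^3$ be a complete embedded minimal surface with injectivity radius zero. There are compact surfaces $M_j$, each of them the closure of a component of the intersection of $\B(\zero,j)$ with a surface similar to $M$, such that the injectivity radius of the latter surface is at least $1-1/j$ on $M_j$. After passing to a subsequence, one of the following holds.
\begin{enumerate}[\rm (a)]
\item The surfaces $M_j$ converge smoothly on compact sets, with multiplicity one, to a connected properly embedded minimal surface which is not simply connected.
\item Outside a closed set $S\subset\R^3$, the surfaces $M_j$ have locally uniformly bounded curvature and converge to a minimal lamination. Every point of $S$ is a limit of points $\by_j\in M_j$ with $|K(\by_j)|\to\infty$. There is a horizontal plane $P$ such that $P\cap S$ is a discrete set with at least two points and $P\setminus S$ is a leaf.
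\end{enumerate}

\item (Colding and Minicozzi \cite[Proposition 1.1]{CM08}.) There is a $\delta>0$ with the following property. If the intrinsic ball of radius $R$ around a point $\by$ of an embedded minimal disc $D\subset\R^3$ lies in $D\setminus bD$, then the component of $D\cap\B(\by,\delta R)$ containing $\by$ lies in the intrinsic ball of radius $R/2$ around $\by$.

\item (Colding and Minicozzi \cite[Corollary 0.4]{CM04}.) There are $c>1$ and $\epsilon_0\in(0,1)$ with the following property. Let $D$ and $D'$ be disjoint embedded minimal surfaces in $\B(\by,cR)$ with boundaries in $b\B(\by,cR)$. If $D$ is a disc containing $\by$ and $D'$ meets $\B(\by,\epsilon_0R)$, then $|K(\by)|\le R^{-2}$.
\end{enumerate}

\begin{lemma}\label{lem:short}
In case {\rm (II)(b)}, let $\bp\in S$ and let $\by_j\to\bp$ be as stated there. Set $C=3c/(2\delta\epsilon_0)$ and let $0<r<1/(4C)$. For all large $j$, every point of $M_j\cap\B(\bp,2r)$ is at intrinsic distance at most $Cr$ from $\by_j$.
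\end{lemma}

\begin{proof}
Set $R=3r/\epsilon_0$, so $cR/\delta=2Cr<1/2$. For large $j$, the closed intrinsic ball of radius $1/2$ around $\by_j$ is an embedded disc in $M_j$. By (III), the component $D_j$ of $M_j\cap\B(\by_j,cR)$ containing $\by_j$ lies within intrinsic distance $Cr$ of $\by_j$. It is a disc by the convex hull property. Since $|K(\by_j)|\to\infty$, (IV) shows that for large $j$ no other component meets the ball $\B(\by_j,3r)$, which contains $\B(\bp,2r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:zeroflux} in general]
By (I) and the proper case, it suffices to exclude that $M$ has injectivity radius zero. Assume that it has, and let $M_j$ be given by (II). These surfaces have zero flux. Each $M_j$ separates the ball $\B(\zero,j)$ into two components, and we let $\bN$ be the unit normal pointing into one of them.

In case (a), the limit surface contains a closed curve with nonzero flux by the proper case. This curve is a $\Cscr^1$ limit of closed curves in $M_j$, a contradiction.

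Consider case (b). Choose distinct points $\bp,\bq\in P\cap S$ such that the open segment between them misses $S$. Set $d=|\bq-\bp|$ and $\be=(\bq-\bp)/d$. Fix $r>0$ so small that Lemma \ref{lem:short} applies, $2\pi r<1/2$, the closed disc in $P$ with centre $\bp$ and radius $r$ meets $S$ only at $\bp$, and
\begin{equation}\label{eq:r}
	2(d-2r)>4Cr.
\end{equation}
Let $\Gamma$ be the circle bounding this disc, and let $\ba=\bp+r\be\in\Gamma$. On the vertical line through $\ba$ there are points $\ba_j\in M_j$ tending to $\ba$. For any such sequence, a compact smooth path in $P\setminus S$ starting at $\ba$ lifts for large $j$, with respect to the vertical projection, to a path in $M_j$ starting at $\ba_j$. The lifts converge to the path, and the tangent planes along them converge to $P$.

We claim that for large $j$ the lift of $\Gamma$ is not closed. Otherwise, for infinitely many $j$ it is a simple closed curve of length less than $1/2$, so it bounds a disc in $M_j$. By Rad\'o's theorem, this disc is a minimal graph over the disc in $P$ bounded by $\Gamma$. By the convex hull property, its point over $\bp$ tends to $\bp$. Lemma \ref{lem:short}, applied with a smaller radius, shows that for large $j$ this point is at intrinsic distance less than $r/2$ from $\by_j$. Hence $\by_j$ lies in the part of the graph over the concentric disc of radius $r/2$. Heinz's curvature estimate for minimal graphs then bounds $|K(\by_j)|$, and this contradiction proves the claim.

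Thus the vertical line through $\ba$ contains two distinct points $\ba_j,\ba_j'\in M_j$ tending to $\ba$. For large $j$, the segment between them is transverse to $M_j$, so we may take them to be consecutive intersection points. Since $M_j$ separates the ball, the third components of $\bN(\ba_j)$ and $\bN(\ba'_j)$ have opposite signs.

Lift the segment from $\ba$ to $\bq-r\be$ twice, starting at $\ba_j$ and at $\ba_j'$. Traverse the first lift forwards and the second one backwards. Both the normal and the direction are reversed on the second lift, so the sum of the two integrals of $\bN\times d\bx$ is a vector whose length tends to $2(d-2r)$. By Lemma \ref{lem:short}, applied at $\bp$ and at $\bq$, the two lifts can be joined into a closed curve in $M_j$ by two arcs of length at most $2Cr$ each. In view of \eqref{eq:r}, this curve has nonzero flux for large $j$. This contradiction completes the proof.
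\end{proof}

\section{Rigidity and extension of isometries}\label{sec:rigid}

The passage from flux to rigidity is classical; see \cite{CMW} and \cite[Section 3]{MT}.

\begin{theorem}\label{th:rigid}
Let $M\subset\R^3$ be a connected complete embedded minimal surface.
\begin{enumerate}[\rm (i)]
\item If $M$ is not a helicoid, then every isometric minimal immersion $M\to\R^3$ is the restriction of an isometry of $\R^3$.
\item Every intrinsic isometry of $M$ extends to an isometry of $\R^3$.
\end{enumerate}
\end{theorem}

\begin{proof}
Both statements are clear for a plane. Assume that $M$ is neither a plane nor a helicoid. By Theorem \ref{th:zeroflux}, there is a two-sided closed curve $\gamma\subset M$ with $\Flux(\gamma)\ne\zero$. Let $X$ and $Y$ be the lifts, to the universal covering surface of $M$, of the inclusion and of another isometric minimal immersion. Their Hopf differentials are holomorphic, and they have the same modulus by the last equation in \eqref{eq:GW}. Hence they differ by a constant factor of modulus one. By the fundamental theorem of surface theory,
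\[
	Y=I\circ(\cos t\,X+\sin t\,X^*)
\]
for some $t\in\R$ and some isometry $I$ of $\R^3$, where $dX^*=\bN\times dX$. At the two endpoints of a lift of $\gamma$, each of the maps $X$ and $Y$ takes equal values, while the values of $X^*$ differ by $\pm\Flux(\gamma)$. Hence $\sin t=0$ and $Y=I\circ(\pm X)$. This proves (i).

Part (ii) follows from (i) unless $M$ is a helicoid. Up to similarity, a helicoid is given by $(s,t)\mapsto(s\cos t,s\sin t,t)$, with the metric $ds^2+(1+s^2)dt^2$. An intrinsic isometry preserves the axis $s=0$, where $|K|$ is maximal, so it has the form $(s,t)\mapsto(\pm s,\pm t+t_0)$. All these maps are induced by screw motions and half-turns of $\R^3$.
\end{proof}

\section{Open problems}\label{sec:problems}

\noindent{\bf A. The size of the flux.}
Our proof of Theorem \ref{th:normal} gives no lower bound for the integral. Example \ref{ex:Enneper} shows that the constant in the following problem cannot exceed $1/2$.

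\begin{problem}
Is there a $c>0$ such that $\bigl|\int_{b\Sigma}\bn\,ds\bigr|\ge c\,\mathrm{Length}(b\Sigma)$ for every freely stable minimal disc $\Sigma$? Can one take $c=1/2$?
\end{problem}

\smallskip
\noindent{\bf B. Surfaces with flux of rank one.}
Theorem \ref{th:zeroflux} is the rank zero case of the {\em one-flux conjecture} of Meeks, P\'erez, and Ros (see \cite{MP}). Our argument does not decide the other case.

\begin{problem}
Suppose that the group of flux vectors of a complete embedded minimal surface $M\subset\R^3$ has rank one. Is $M$ a catenoid, one of Riemann's examples, or a doubly periodic Scherk surface?
\end{problem}

\smallskip
\noindent{\bf C. Surfaces of constant mean curvature.}
Meeks also conjectured the rigidity of complete embedded surfaces with nonzero constant mean curvature; see \cite{MT} for partial results. If such a surface is proper, then it bounds a minimally convex domain, and Theorems \ref{th:extremal}, \ref{th:disc}, and \ref{th:normal} apply whenever this domain has a handle.

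\begin{problem}
Does the boundary of an extremal disc in this domain obstruct noncongruent isometric immersions of the surface with the same mean curvature?
\end{problem}

\end{document}
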